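# Vanishing Viscosity Solutions with Small Amplitude and Unbounded Variation

Claude

*Autonomous unpublished manuscript*

**Contents**

1 - Introduction
2 - Parabolic estimates
3 - Outline of the BV estimates
4 - A frame adapted to viscous travelling waves
5 - Gradient decomposition and source terms
6 - Wave interactions on a square
7 - Decay of positive waves
8 - The amplitude bound
9 - Proof of the uniform estimates
10 - The vanishing viscosity limit
References

## 1 - Introduction

Let $f$ be a smooth map from a neighborhood of the origin in $\mathbb R^n$ into $\mathbb R^n$, with $n\ge2$ and $f(0)=0$. We study the system of conservation laws

$$u_t+f(u)_x=0,\qquad u(0,x)=\bar u(x),\tag{1.1}$$

through its viscous approximations

$$u^\varepsilon_t+f(u^\varepsilon)_x=\varepsilon u^\varepsilon_{xx},\qquad u^\varepsilon(0,x)=\bar u(x).\tag{1.2}$$

The initial datum will be small in $\mathbf L^\infty$, and nothing is assumed about its total variation.

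At the origin, the system is required to be *strictly hyperbolic* and *genuinely nonlinear* in each field. Write $f_{i,jk}\doteq\partial_{u_j}\partial_{u_k}f_i(0)$. After a linear change of the unknown, these two conditions read

$$Df(0)=\operatorname{diag}(\lambda_1,\dots,\lambda_n),\qquad \lambda_1<\dots<\lambda_n,\qquad f_{i,ii}=1.\tag{1.3}$$

We use the norm $|u|=\max_i|u_i|$, and fix $\Gamma\ge1$ such that

$$\|f\|_{\mathcal C^3(\{|u|\le1/\Gamma\})}\le\Gamma,\qquad \lambda_{i+1}-\lambda_i\ge1/\Gamma.\tag{1.4}$$

The strength of three-wave resonances [MR] is measured by

$$\sigma\doteq\max\big\{|f_{i,jk}|\,;\ i,j,k\ \text{pairwise distinct}\big\}.\tag{1.5}$$

For $n=2$ we set $\sigma=0$. One also has $\sigma=0$ for every system with a full set of Riemann coordinates.

For $2\times2$ systems, Glimm and Lax [GL] discovered that genuine nonlinearity regularizes bounded data. If $\|\bar u\|_{\mathbf L^\infty}$ is small, then (1.1) has a global solution whose variation per unit length decays like $1/t$. An additional geometric hypothesis in their work was removed by Bianchini, Colombo and Monti [BCM]. Related results for larger systems are in [TY], [Ch], and the decay of positive waves in small BV solutions is proved in [BC]. All these works rely on approximations built from Riemann problems.

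It is natural to ask whether the solutions of (1.2) behave in the same way, uniformly in $\varepsilon$. Three lines of work bear on this question.

**1 - Invariant regions and compensated compactness.** For genuinely nonlinear $2\times2$ systems, DiPerna [DP] obtained strongly convergent subsequences of $u^\varepsilon$, provided that a uniform $\mathbf L^\infty$ bound is available. Such a bound follows from convex invariant regions [CCS] or from suitable entropies [D], both of which require special structure. The method gives no BV bound on the limit.

**2 - One-sided gradient bounds.** For a scalar law with convex flux, Oleinik's inequality $u^\varepsilon_x\le C/t$ comes from the maximum principle [O]. Haspot and Jana [HJ2] recently used viscous approximations to obtain an Oleinik estimate for a class of Temple systems.

**3 - Decomposition along travelling waves.** Bianchini and Bressan [BiB1] proved uniform BV bounds, stability and convergence for all strictly hyperbolic systems, when the *total variation* of the datum is small. For extensions to some nonlinear viscosities see [HJ1]. This theory does not reach merely bounded data, nor periodic data over long times.

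To our knowledge, for a general genuinely nonlinear $2\times2$ system it has remained open whether $u^\varepsilon$ even stays uniformly bounded when $\bar u$ is small in $\mathbf L^\infty$. We prove that it does, together with the full Glimm–Lax decay estimate.

The key idea is taken from [BiB1]. One expands $u_x$ in a basis for which viscous travelling waves produce no source terms. The remaining sources are then controlled by a transversal interaction functional and an area functional. Here the basis is built from a linear ODE in the variable $x$, so that it depends nonlocally on $u$. The sources become exactly bilinear, and a normalization of the basis cancels their leading part. The resulting error is small enough to be beaten by the spreading of rarefactions.

We can now state our two theorems.

**Theorem 1.** *Given $n$ and $\Gamma$, there exist constants $\sigma_0,\eta_0,C>0$ with the following property. Let $f$ satisfy (1.3)–(1.4) with $\sigma\le\sigma_0$, and assume*

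$$\eta\doteq\|\bar u\|_{\mathbf L^\infty}\le\eta_0.$$

*Then, for every $\varepsilon>0$, the problem (1.2) has a global bounded solution. For all $t>0$, $a<b$ and $i=1,\dots,n$ it satisfies:*

**Amplitude bound:**
$$\|u^\varepsilon(t)\|_{\mathbf L^\infty}\le C\eta.\tag{1.6}$$

**BV bound:**
$$\operatorname{Tot.Var.}\{u^\varepsilon(t);[a,b]\}\le C\Big(\frac{b-a}{t}+\eta\Big).\tag{1.7}$$

**Decay of positive waves:**
$$\int_a^b\big(u^\varepsilon_{i,x}(t,x)\big)_+dx\le C\Big(\frac{b-a}{t}+(\eta+\sigma)\eta\Big).\tag{1.8}$$

*If $\bar u$ has period $P$, the variation of $u^\varepsilon(t)$ over a period is at most $CP/t$.*

**Theorem 2.** *In the same setting, with $\eta_0$ possibly decreased depending on $f$, the following holds.*

**Compactness:** *Every sequence $\varepsilon\to0$ has a subsequence along which $u^\varepsilon$ converges in $\mathcal C(]0,\infty[\,;\mathbf L^1_{loc})$. Each limit is a weak solution of (1.1). It satisfies (1.6)–(1.7), and the entropy inequality for every convex entropy.*

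**Forward uniqueness:** *Two such limits which agree at a time $t_0>0$ agree at all later times.*

**Convergence:** *If $\bar u$ has locally bounded variation, however large, then the whole family $u^\varepsilon$ converges as $\varepsilon\to0$.*

Some comments relate these statements to the earlier work.

**1.** For $n=2$ the only assumptions on $f$ are strict hyperbolicity and genuine nonlinearity at one state. Thus, for small data, the bound assumed in DiPerna's theorem always holds, and the solutions that theorem produces have locally bounded variation for $t>0$.

**2.** For $n\ge3$ the theorems cover an open set of fluxes. Neither Riemann coordinates nor an entropy is needed.

**3.** Both terms in (1.7) are necessary, as shown by periodic sawtooth solutions of Burgers' equation and by a single shock.

**Remark 1.1.** For data which are merely bounded, we do not prove that different subsequences have the same limit. Uniqueness for the inviscid problem, under additional assumptions on the data or on the decay, is studied in [BMV], [CFK]; see also the survey [B]. Linearly degenerate fields and general viscosity matrices are not treated here.

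Sections 2 and 3 reduce Theorem 1 to one proposition. The decomposition is constructed in Sections 4 and 5, and its source terms are estimated in Section 6. Sections 7 and 8 prove the proposition, and the last two sections deduce the theorems.

## 2 - Parabolic estimates

The inequalities (1.6)–(1.8) are invariant under the rescaling $(t,x)\mapsto(t/\varepsilon,x/\varepsilon)$. Until Section 10 we therefore work with

$$u_t+f(u)_x=u_{xx},\qquad u(0)=\bar u.\tag{2.1}$$

The symbol $\mathcal O(1)$ denotes a quantity bounded in terms of $n$ and $\Gamma$ only. Set

$$A(u)\doteq Df(u),\qquad F(u)\doteq f(u)-A(0)u,\qquad B(u)\doteq DF(u),$$

and fix $C_0=C_0(n,\Gamma)\ge1$ such that $|F(u)|\le C_0|u|^2$.

Let $G$ be the heat kernel, and let $H(t,x)$ be the diagonal matrix with entries $G(t,x-\lambda_it)$. Then

$$u(t)=H(t)*\bar u-\int_0^tH_x(t-s)*F(u(s))\,ds.\tag{2.2}$$

Recall that $\|G(t)\|_{\mathbf L^1}=1$ and $\|G_x(t)\|_{\mathbf L^1}\le t^{-1/2}$. For $L>0$ we use the uniformly local norm

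$$\|g\|_L\doteq\sup_a\int_a^{a+L}|g(x)|\,dx.$$

It satisfies $\|k*g\|_L\le\|k\|_{\mathbf L^1}\|g\|_L$ for scalar kernels $k$.

**Lemma 2.1.** *There is $c_0=c_0(n,\Gamma)\in\,]0,1/4]$ such that the following holds for all sufficiently small $m,M>0$.*

*(i) If $\|\bar u\|_{\mathbf L^\infty}\le m$, the solution exists for $t\le c_0m^{-2}$, and there*
$$\|u(t)\|_{\mathbf L^\infty}\le2m,\qquad\|u_x(t)\|_{\mathbf L^\infty}\le2m/\sqrt t.$$

*(ii) If $|u|\le M$ on $[0,t]\times\mathbb R$, then for every bounded interval $J$*
$$\Big|\int_Ju_i(t,x)\,dx\Big|\le|J|\,\|\bar u\|_{\mathbf L^\infty}+2C_0M^2t.\tag{2.3}$$

*(iii) If in addition $t\ge2\tau$, where $\tau\doteq c_0M^{-2}$, then for every $L>0$*
$$\|u_x(t)\|_{\mathbf L^\infty}=\mathcal O(1)M^2,\qquad\|u_{xx}(t)\|_L=\mathcal O(1)M\sup_{t-\tau\le s\le t}\|u_x(s)\|_L.$$

**Proof.** On the ball $|u|\le2m$, the right hand side of (2.2) has Lipschitz constant $\mathcal O(1)m\sqrt t$. The same factor appears when (2.2) is differentiated and $\sup_t\sqrt t\,\|u_x(t)\|_{\mathbf L^\infty}$ is estimated. For $c_0$ small this gives (i).

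Integrating (2.2) over $J$ gives (ii), because the last term is the $x$-derivative of a function bounded by $C_0M^2t$.

By (i), restarted at time $s-\tau$, we have $\|u_x(s)\|_{\mathbf L^\infty}=\mathcal O(1)M^2$ for all $s\in[\tau,t]$. Now restart (2.2) at $t-\tau$, differentiate twice, and use $F(u)_{xx}=\mathcal O(1)(M|u_{xx}|+|u_x|^2)$. Call $S$ the supremum in (iii), and let $Y\doteq\sup_{0<s\le\tau}\sqrt s\,\|u_{xx}(t-\tau+s)\|_L$. Then

$$Y\le\mathcal O(1)\big(S+M\sqrt\tau\,Y+\tau\sup\|u_x\|_{\mathbf L^\infty}S\big).$$

Since $M\sqrt\tau=\sqrt{c_0}$ is small, $Y=\mathcal O(1)S$. This proves (iii). ∎

Bounded solutions are smooth for $t>0$, and all their derivatives are bounded on compact subintervals of positive times. This justifies the computations below.

## 3 - Outline of the BV estimates

We may assume $\eta>0$. Fix constants $\Theta,K$, depending only on $n$ and $\Gamma$, such that

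$$\Theta=640\,C_0,\qquad K\ge40,\qquad K^2\ge2\Theta,\qquad c_0K^2\ge1,\tag{3.1}$$

and put $M\doteq K\eta$. We shall propagate in time the two inequalities

$$\|u(t)\|_{\mathbf L^\infty}\le M,\qquad\|u_x(t)\|_{Mt}\le12\,nM.\tag{3.2}$$

The length $Mt$ is the distance over which waves of one family can interact by time $t$.

**Proposition 3.1.** *Let $M$ and $\sigma$ be sufficiently small, depending on $n,\Gamma$. Assume that (3.2) holds for $0<t\le T$, where $T\ge c_0\eta^{-2}$, and set $L\doteq MT$. Then, for each $i$ and each interval $J$ with $|J|\le L$,*

$$\int_J\big(u_{i,x}(T,x)\big)_+dx\le\frac{4|J|}{T}+\mathcal O(1)(M+\sigma)M.\tag{3.3}$$

*Moreover,*

$$\|u(T)\|_{\mathbf L^\infty}\le M/2.\tag{3.4}$$

The hypotheses of this proposition are in force throughout Sections 4–8. By (3.1),

$$L\ge1/M,\qquad L^2\ge T,\qquad c_0M^{-2}\le T/(2\Theta).\tag{3.5}$$

For $t\ge T/(2\Theta)$, an interval of length $L$ is covered by $\mathcal O(1)$ intervals of length $Mt$. Hence (3.2) and Lemma 2.1(iii) give, for $t\in[T/\Theta,T]$,

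$$\|u_x\|_L=\mathcal O(1)M,\qquad\|u_x\|_{\mathbf L^\infty}=\mathcal O(1)M^2,\qquad\|u_{xx}\|_L=\mathcal O(1)M^2.\tag{3.6}$$

The proof rests on the following count. On a square of side $L$ in the $t$-$x$ plane, the variation is of order $M$. We show that the new waves produced in such a square have total strength $\mathcal O(1)(M+\sigma)M^2$. During the time interval $[T/2,T]$, a packet of waves of width $L$ meets $\mathcal O(1)/M$ squares. It therefore collects an error $\mathcal O(1)(M+\sigma)M$, which is much smaller than the bound in (3.2).

## 4 - A frame adapted to viscous travelling waves

The derivative of a travelling profile $U$ with speed $s$ satisfies $U''=(A(U)-s)U'$. Its *direction* thus evolves like that of a solution of

$$\xi_x=A(u)\,\xi,\tag{4.1}$$

an equation in which the speed does not appear. For any function $u(t,\cdot)$ of small amplitude, (4.1) has $n$ invariant directions close to the coordinate axes $e_1,\dots,e_n$. We use them in place of the center manifold vectors of [BiB1]. Such splittings are classical in the theory of exponential dichotomies [Co], and are used along shock profiles in [ZH]. What we need is their dependence on $u$.

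Set $c\doteq1/(2\Gamma)$. Let $\mu$ be the sum of the unit mass at the origin and the measure $e^{-c|s|}ds$.

**Lemma 4.1.** *On $[T/\Theta,T]\times\mathbb R$ there exist smooth vectors $R_i=e_i+\mathcal O(1)M$ and smooth scalars $\Lambda_i=\lambda_i+\mathcal O(1)M$ such that*

$$R_{i,x}=\big(A(u)-\Lambda_i\big)R_i.\tag{4.2}$$

*At each fixed time they have the following properties.*

*(i) There are kernels $k_i,\ell_i$, the same for both choices $\partial=\partial_x$ and $\partial=\partial_t$, such that*

$$\partial R_i(x)=\int k_i(x,y)\,\partial u(y)\,dy,\qquad\partial\Lambda_i(x)=\int\ell_i(x,s)\,\partial u(x+s)\,d\mu(s).\tag{4.3}$$

*(ii) One has $\ell_i=\mathcal O(1)$ and*

$$k_i(x,y)e_m=k_{im}(x-y)+\mathcal O(1)Me^{-c|x-y|},\qquad k_{im}(s)=\mathcal O(1)e^{-c|s|}.\tag{4.4}$$

*For $i\ne m$, the vectors $\bar k_{im}\doteq\int k_{im}(s)\,ds$ satisfy*

$$\bar k_{im}-\bar k_{mi}=\mathcal O(1)\sigma.\tag{4.5}$$

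*(iii) One has*

$$\Big\|\Lambda_{i,x}-\sum_mf_{i,im}\,u_{m,x}\Big\|_L=\mathcal O(1)M^2.\tag{4.6}$$

**Proof. 1.** Fix $i$. For $j\ne i$, let $g_{ji}$ be the decaying fundamental solution of $\partial_x-(\lambda_j-\lambda_i)$. It is a one-sided exponential, with

$$|g_{ji}(s)|\le e^{-2c|s|},\qquad\int g_{ji}=\frac1{\lambda_i-\lambda_j}.$$

We look for $\xi=e_i+p$, with $p_i=0$, such that

$$p_j=g_{ji}*\Big[(B(u)\xi)_j-(B(u)\xi)_i\,p_j\Big],\qquad j\ne i.\tag{4.7}$$

Since $B(u)=\mathcal O(1)M$, the right hand side is a contraction on the unit ball of the space of bounded continuous functions. Its fixed point satisfies $p=\mathcal O(1)M$. By the implicit function theorem, $p$ depends smoothly on $u(t,\cdot)$ in that space. The construction commutes with translations, so $p$ is smooth in $(t,x)$, with bounded derivatives. From (4.7),

$$\xi_x=\big(A(u)-\lambda_i-(B(u)\xi)_i\big)\xi.$$

**2.** Differentiating (4.7) gives

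$$\partial p_j=g_{ji}*\Big[\sum_mf_{j,im}\,\partial u_m+\mathcal O(1)M\,\partial u+\mathcal O(1)M\,\partial p\Big].$$

Here the factors $\mathcal O(1)M$ stand for row vectors, depending on $(t,x)$ but not on the choice of $\partial$. Because $e^{-2c|\cdot|}*e^{-c|\cdot|}=\mathcal O(1)e^{-c|\cdot|}$, this linear equation is solved by a Neumann series. We obtain

$$\partial p_j(x)=\sum_m\int\Big[f_{j,im}\,g_{ji}(x-y)+\mathcal O(1)Me^{-c|x-y|}\Big]\partial u_m(y)\,dy.\tag{4.8}$$

**3.** It remains to choose the length of the vector. Let $g(s)\doteq ce^{-2c|s|}$, which has integral one. Define

$$\alpha_{im}\doteq\frac{f_{i,im}}{\lambda_m-\lambda_i}\quad(m\ne i),\qquad\alpha_{ii}\doteq0,\qquad a_i\doteq\sum_m\alpha_{im}\,g*u_m,$$

$$R_i\doteq e^{a_i}\xi,\qquad\Lambda_i\doteq\lambda_i+(B(u)\xi)_i-a_{i,x}.$$

Then (4.2) holds. Since $a_{i,x}=\sum_m\alpha_{im}\,g'*u_m$, the formulas (4.3)–(4.4) follow from (4.8), with

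$$k_{im}=\alpha_{im}\,g\,e_i+\sum_{j\ne i}f_{j,im}\,g_{ji}\,e_j.$$

For $m\ne i$, the terms with $j\ne m$ have size $\mathcal O(1)\sigma$. Therefore

$$\bar k_{im}=\alpha_{im}e_i+\alpha_{mi}e_m+\mathcal O(1)\sigma,$$

which proves (4.5).

**4.** Finally,

$$\Lambda_{i,x}=\sum_mf_{i,im}u_{m,x}+\mathcal O(1)M\big(|u_x|+|p_x|\big)-\sum_m\alpha_{im}\,g*u_{m,xx}.$$

By (4.8) and (3.6), this yields (4.6). ∎

The choice of $\alpha_{im}$ in Step 3 imitates the passage to Riemann coordinates, in which the eigenvector fields commute.

## 5 - Gradient decomposition and source terms

Let $R$ be the matrix with columns $R_i$. We define the components $v_i,w_i$ by

$$u_x=\sum_iv_iR_i,\qquad u_t=\sum_iw_iR_i.\tag{5.1}$$

From $u_t=u_{xx}-A(u)u_x$ and (4.2) we get the exact relation

$$w_i=v_{i,x}-\Lambda_iv_i.\tag{5.2}$$

It is convenient to introduce

$$q_i\doteq w_i+\lambda_iv_i=v_{i,x}-(\Lambda_i-\lambda_i)v_i.$$

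By (4.3) and (3.6) one has $R_x=\mathcal O(1)M^2$. Hence

$$\|v\|_L=\mathcal O(1)M,\qquad\|v\|_{\mathbf L^\infty}+\|v-u_x\|_L+\|v_x\|_L+\|q\|_L=\mathcal O(1)M^2.\tag{5.3}$$

Write $\mathcal L_iz\doteq z_t+(\Lambda_iz)_x-z_{xx}$. The identity $u_{xt}=u_{tx}$, together with (5.2), gives

$$\mathcal L_iv_i=\phi_i,\qquad\phi\doteq R^{-1}(R_xw-R_tv).\tag{5.4}$$

Differentiating (5.2) in time and using $v_{i,t}=w_{i,x}+\phi_i$, we also find

$$\mathcal L_iq_i=\phi_{i,x}+\psi_i,\qquad\psi_i\doteq\Lambda_{i,x}w_i-\Lambda_{i,t}v_i-(\Lambda_i-\lambda_i)\phi_i.\tag{5.5}$$

**Remark 5.1.** For a travelling wave with speed $s$ one has $w=-sv$, $R_t=-sR_x$ and $\Lambda_{i,t}=-s\Lambda_{i,x}$. All sources then vanish. This is the property on which the method of [BiB1] is based.

We measure interactions by two densities. In the integrands below, a superscript $s$ means evaluation at $(t,x+s)$, and all other functions are evaluated at $(t,x)$:

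$$\mathcal J_0\doteq\sum_{i\ne m}\int|v_i|\,|v_m^s|\,d\mu(s),$$

$$\mathcal J_1\doteq\sum_i\int|v_iq_i^s-v_i^sq_i|\,d\mu(s)+\sum_{i\ne m}\int\big(|v_i|\,|q_m^s|+|q_i|\,|v_m^s|\big)\,d\mu(s).$$

**Lemma 5.2.** *The source terms satisfy*

$$\phi=\mathcal O(1)\big[(M+\sigma)\mathcal J_0+\mathcal J_1\big],\qquad\psi=\mathcal O(1)\big[\mathcal J_0+\mathcal J_1\big].\tag{5.6}$$

**Proof. 1.** Inserting (5.1) in (4.3), we obtain

$$(R_xw-R_tv)(x)=\sum_{i,m}\int k_i(x,y)R_m(y)\,\big[v_m(y)w_i(x)-w_m(y)v_i(x)\big]\,dy.\tag{5.7}$$

The expression in brackets equals

$$\big[v_m(y)q_i(x)-q_m(y)v_i(x)\big]+(\lambda_m-\lambda_i)\,v_m(y)v_i(x).\tag{5.8}$$

The first part of (5.8) contributes $\mathcal O(1)\mathcal J_1$ to (5.7). The second part is present only when $m\ne i$. By (4.4), its contribution is

$$\sum_{i\ne m}(\lambda_m-\lambda_i)\,v_i(x)\int k_{im}(x-y)v_m(y)\,dy+\mathcal O(1)M\mathcal J_0.\tag{5.9}$$

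**2.** Writing $v_m(y)-v_m(x)$ as the integral of $v_{m,x}$ and changing the order of integration, we have

$$\int k_{im}(x-y)v_m(y)\,dy=\bar k_{im}v_m(x)+\mathcal O(1)\int e^{-c|x-y|}|v_{m,x}(y)|\,dy.$$

Since $v_{m,x}=q_m+\mathcal O(1)Mv_m$, the last term contributes $\mathcal O(1)(\mathcal J_1+M\mathcal J_0)$ to (5.9). What is left is

$$\sum_{i<m}(\lambda_m-\lambda_i)(\bar k_{im}-\bar k_{mi})\,v_iv_m=\mathcal O(1)\sigma\mathcal J_0,$$

by (4.5). This proves the bound on $\phi$.

**3.** By (4.3), the quantity $\Lambda_{i,x}w_i-\Lambda_{i,t}v_i$ is a sum of integrals of the expressions (5.8), with $y=x+s$, against bounded multiples of $\mu$. The bound on $\psi$ follows. ∎

## 6 - Wave interactions on a square

We first record two estimates for scalar equations on a strip $[t_1,t_2]\times\mathbb R$. Let $z,z^\sharp$ be smooth and decay at infinity, and assume

$$z_t+(\Lambda z)_x-z_{xx}=S,\qquad z^\sharp_t+(\Lambda^\sharp z^\sharp)_x-z^\sharp_{xx}=S^\sharp,$$

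with smooth bounded drifts. Set

$$\mathcal N(z)\doteq\|z(t_1)\|_{\mathbf L^1}+\iint|S|\,dx\,dt,$$

and define $\mathcal N(z^\sharp)$ in the same way. Note that $\|z(t)\|_{\mathbf L^1}\le\mathcal N(z)$ for all $t\in[t_1,t_2]$.

**Lemma 6.1.** *(i) If $\inf\Lambda^\sharp-\sup\Lambda\ge c$, then for every $s\in\mathbb R$*

$$\iint|z(t,x)|\,|z^\sharp(t,x+s)|\,dx\,dt\le c^{-1}\mathcal N(z)\mathcal N(z^\sharp).$$

*(ii) If $\Lambda^\sharp=\Lambda$ and $\sup\Lambda-\inf\Lambda\le c$, then*

$$\iiint e^{-c|x-y|}\,\big|z(t,x)z^\sharp(t,y)-z(t,y)z^\sharp(t,x)\big|\,dx\,dy\,dt\le6c^{-2}\mathcal N(z)\mathcal N(z^\sharp).$$

**Proof.** Part (i) is Lemma 7.1 in [BiB1], applied to $z$ and a translate of $z^\sharp$.

For (ii), we insert a weight in the area functional of [BiB1], [BiB2]. As in the theory of non-intersecting diffusions [KM], the determinant

$$W(t,x,y)\doteq z(t,x)z^\sharp(t,y)-z(t,y)z^\sharp(t,x)$$

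vanishes on the diagonal and solves a parabolic equation in the plane:

$$W_t+\big(\Lambda(t,x)W\big)_x+\big(\Lambda(t,y)W\big)_y-W_{xx}-W_{yy}=\Xi.$$

Its source satisfies

$$\iint_{x<y}|\Xi|\le\|S\|_{\mathbf L^1}\|z^\sharp\|_{\mathbf L^1}+\|z\|_{\mathbf L^1}\|S^\sharp\|_{\mathbf L^1}.$$

By Kato's inequality, $|W|$ is a subsolution with source $|\Xi|$. Multiply by $\Phi(y-x)$, where $\Phi(s)\doteq1-e^{-cs}$, and integrate over $\{x<y\}$. Both $\Phi$ and $W$ vanish on the boundary, so there are no boundary terms. Moreover,

$$2\Phi''(y-x)+\big(\Lambda(t,y)-\Lambda(t,x)\big)\Phi'(y-x)\le-c^2e^{-c(y-x)}.$$

Hence

$$\frac d{dt}\iint_{x<y}\Phi\,|W|+c^2\iint_{x<y}e^{-c(y-x)}|W|\le\iint_{x<y}|\Xi|.$$

Integrating in time and using the antisymmetry of $W$, we obtain (ii). ∎

Now let $[t_1,t_2]\subset[T/\Theta,T]$, with $t_2-t_1\le L$. For a function $z(t,x)$, define

$$[\![z]\!]\doteq\sup_a\int_{t_1}^{t_2}\!\int_a^{a+L}|z|\,dx\,dt.$$

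**Lemma 6.2.** *On every such time interval,*

$$[\![\phi]\!]=\mathcal O(1)(M+\sigma)M^2.\tag{6.1}$$

**Proof.** Call $I_0\doteq[\![\mathcal J_0]\!]$, $I_1\doteq[\![\mathcal J_1]\!]$ and $I\doteq I_0+I_1$. By (5.6), $[\![\phi]\!]+[\![\psi]\!]=\mathcal O(1)I$.

**1.** Fix $a\in\mathbb R$. Choose a smooth cutoff $\chi$, with values in $[0,1]$, equal to one on $[a-L,a+2L]$ and supported in $[a-2L,a+3L]$. We can require $\chi'=\mathcal O(1)/L$ and $\chi''=\mathcal O(1)/L^2$. Then

$$\mathcal L_i(\chi v_i)=\chi\phi_i+(\Lambda_i\chi'-\chi'')v_i-2\chi'v_{i,x}.$$

The time interval has length at most $L$, so (5.3) gives

$$\mathcal N(\chi v_i)=\mathcal O(1)(M+I).\tag{6.2}$$

**2.** In the same way, (5.5) gives $\mathcal L_i(\chi q_i)=P_i+Q_{i,x}$, where

$$P_i=\chi\psi_i-\chi'\phi_i+(\Lambda_i\chi'+\chi'')q_i,\qquad Q_i=\chi\phi_i-2\chi'q_i.$$

In this step, $\|\cdot\|$ denotes the norm in $\mathbf L^1([t_1,t_2]\times\mathbb R)$. By (5.3),

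$$\|P_i\|+\|Q_i\|=\mathcal O(1)(M^2+I).$$

To remove the derivative $Q_{i,x}$, let $\omega_i$ solve

$$\mathcal L_i\omega_i+\omega_i=Q_{i,x},\qquad\omega_i(t_1)=0.$$

Then $\omega_i$ is the space-time convolution of $Q_i-(\Lambda_i-\lambda_i)\omega_i$ with the kernel $e^{-t}G_x(t,x-\lambda_it)$, which is integrable on $\{t>0\}$. Hence $\|\omega_i\|\le\mathcal O(1)(\|Q_i\|+M\|\omega_i\|)$. For $M$ small,

$$\|\omega_i\|=\mathcal O(1)(M^2+I).\tag{6.3}$$

The function $\tilde q_i\doteq\chi q_i-\omega_i$ satisfies $\mathcal L_i\tilde q_i=P_i+\omega_i$. Therefore

$$\mathcal N(\tilde q_i)=\mathcal O(1)(M^2+I).\tag{6.4}$$

**3.** We now integrate $\mathcal J_0$ and $\mathcal J_1$ over $[t_1,t_2]\times[a,a+L]$.

Consider first the range $|s|>L$. Every product contains a factor $v_j$, which we bound in $\mathbf L^\infty$. The other factor is bounded in the norm $\|\cdot\|_L$. By (5.3), this range contributes $\mathcal O(1)M^3Le^{-cL}=\mathcal O(1)M^3$.

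In the range $|s|\le L$ we can replace $v_i$ by $\chi v_i$ and $q_i$ by $\tilde q_i+\omega_i$. By (5.3) and (6.3), the terms containing some $\omega_i$ contribute $\mathcal O(1)M^2(M^2+I)$.

All remaining terms are covered by Lemma 6.1, whose hypotheses hold because $\Lambda_i=\lambda_i+\mathcal O(1)M$. We use part (i) for products of different families and part (ii) for the determinants. The determinants vanish at $s=0$, so the point mass in $\mu$ does not affect them. Taking the supremum over $a$, from (6.2) and (6.4) we obtain

$$I_0=\mathcal O(1)(M+I)^2,\qquad I_1=\mathcal O(1)(M+I)(M^2+I).\tag{6.5}$$

**4.** In particular, $I\le C_1(M+I)^2$ for some constant $C_1(n,\Gamma)$. The quantity $I$ depends continuously on $t_2$ and vanishes when $t_2=t_1$. If $4C_1M<1$, it can never reach the value $M$. Hence $I\le4C_1M^2$, and then (6.5) gives $I_1=\mathcal O(1)M^3$. The first estimate in (5.6) now yields (6.1). ∎

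## 7 - Decay of positive waves

In this section we prove (3.3). The argument follows the wave packet backward in time with a solution of the adjoint equation. Duality of this kind goes back to [O], and is developed for Hamilton–Jacobi equations in [E].

Fix the index $i$. Replacing $x$ by $x-\lambda_it$ and $f(u)$ by $f(u)-\lambda_iu$, we can assume, here and in Section 8, that

$$\lambda_i=0.$$

This change does not affect $F$, $v$, $\phi$ or the norms $\|\cdot\|_L$. A sheared square is covered by $\mathcal O(1)$ ordinary squares, so (6.1) remains valid. Now $\Lambda_i=\mathcal O(1)M$, and $|\lambda_j|\ge1/\Gamma$ for $j\ne i$.

**1.** Waves of the other families also compress and expand the $i$-characteristics. To account for this, we measure lengths with the density

$$\rho\doteq1+\sum_{j\ne i}\frac{c_j}{\lambda_j}\,u_j,\qquad c_j\doteq f_{i,ij}.\tag{7.1}$$

For $M$ small, $1/2\le\rho\le2$. By (2.1),

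$$\mathcal L_i\rho=\Lambda_{i,x}-\sum_{j\ne i}\frac{c_j}{\lambda_j}\big(\lambda_ju_j+F_j(u)\big)_x+\big(\Lambda_i(\rho-1)\big)_x.$$

According to (4.6) and (1.3), the main part of $\Lambda_{i,x}$ is $u_{i,x}+\sum_{j\ne i}c_ju_{j,x}$. The terms $c_ju_{j,x}$ thus cancel. Using (3.6) and (5.3), we obtain

$$\mathcal L_i\rho=v_i+E,\qquad\|E(t)\|_L=\mathcal O(1)M^2.\tag{7.2}$$

**2.** Let $J=[a,b]$ have length at most $L$. Take any smooth function $\varphi_T$ supported in $J$, with $0\le\varphi_T\le1$. On $[T/2,T]$, solve the backward problem

$$\varphi_t+\Lambda_i\varphi_x+\varphi_{xx}=0,\qquad\varphi(T)=\varphi_T.$$

By (3.5), $|\Lambda_i|/L+1/L^2\le C_2/T$ for some $C_2(n,\Gamma)$. Hence the two functions

$$\exp\Big(C_2\frac{T-t}T-\frac{x-b}L\Big),\qquad\exp\Big(C_2\frac{T-t}T+\frac{x-a}L\Big)$$

are upper solutions of the backward problem. The maximum principle gives

$$0\le\varphi(t,x)\le\mathcal O(1)\,e^{-\operatorname{dist}(x,J)/L}.\tag{7.3}$$

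For every smooth $z$ with bounded derivatives we have $\frac d{dt}\int\varphi z\,dx=\int\varphi\,\mathcal L_iz\,dx$.

**3.** Apply this identity first with $z=v_i$, and call $m(t)\doteq\int\varphi v_i\,dx$. Split $[T/2,T]$ into $\mathcal O(1)/M$ intervals of length at most $L$. By (7.3) and Lemma 6.2,

$$|m(t)-m(T)|\le\int_{T/2}^T\!\int\varphi\,|\phi_i|\,dx\,dt=\mathcal O(1)(M+\sigma)M.$$

Next take $z=\rho$. By (7.2)–(7.3),

$$\frac d{dt}\int\varphi\rho\,dx=m(t)+\mathcal O(1)M^2=m(T)+\mathcal O(1)(M+\sigma)M.$$

The integral on the left is nonnegative at $t=T/2$, and is at most $2|J|$ at $t=T$. Integrating in time, we conclude

$$\int\varphi_T\,v_i(T)\,dx\le\frac{4|J|}T+\mathcal O(1)(M+\sigma)M.$$

Take the supremum over $\varphi_T$ and recall that $\|v-u_x\|_L=\mathcal O(1)M^2$. This proves (3.3). ∎

## 8 - The amplitude bound

We now prove (3.4). By (3.3), a large value of $u_i(T,\cdot)$ forces a large average over a nearby interval. We show that such averages are small. Set

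$$h\doteq L/16,\qquad t_1\doteq T/\Theta.$$

**1.** By (2.3) and (3.1), for every interval $J$ with $|J|\le2h$,

$$\Big|\int_Ju_i(t_1,x)\,dx\Big|\le\Big(\frac2K+\frac{32C_0}\Theta\Big)Mh\le\frac{Mh}{10}.\tag{8.1}$$

In the next three steps we transport this bound to time $T$, by comparing the $i$-th equation with Burgers' equation.

**2.** Since $\lambda_i=0$, Taylor's formula gives

$$f_i(u)=\frac{u_i^2}2+u_i\sum_{j\ne i}c_ju_j+\sum_{j\ne i}d_ju_j^2+\mathcal O(1)(M+\sigma)M^2,$$

with $d_j\doteq f_{i,jj}/2$. The terms $u_j^2$ can be removed by a change of the unknown. Define

$$z\doteq u_i-\sum_{j\ne i}\frac{d_j}{\lambda_j}u_j^2,\qquad\mathcal F\doteq f_i(u)-u_{i,x}-\sum_{j\ne i}d_ju_j^2.$$

We have $(u_j^2)_t+\lambda_j(u_j^2)_x=2u_j\big(u_{j,xx}-F_j(u)_x\big)$. By (3.6), for $t\in[t_1,T]$ it follows that

$$z_t+\mathcal F_x=E',\qquad\|E'(t)\|_L=\mathcal O(1)M^3.\tag{8.2}$$

**3.** The terms $u_iu_j$ are removed by a change of the space variable. With $\rho$ as in (7.1), define $y(t,x)$ by

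$$y_x=\rho,\qquad y_t=\sum_{j\ne i}\frac{c_j}{\lambda_j}\big(u_{j,x}-f_j(u)\big).$$

These two equations are compatible because of (2.1). Let $x=X(t,y)$ be the inverse map. Since $u_x=\mathcal O(1)M^2$,

$$X_t=-\frac{y_t}\rho=\sum_{j\ne i}c_ju_j+\mathcal O(1)M^2.$$

Consider $\zeta\doteq z/\rho$ as a function of $(t,y)$. Then

$$\zeta=u_i+\mathcal O(1)M^2,\qquad\zeta_y=u_{i,x}+\mathcal O(1)M^3.$$

Combining these expansions, we find

$$\mathcal F-zX_t=\frac{\zeta^2}2-\zeta_y+\mathcal O(1)(M+\sigma)M^2.\tag{8.3}$$

**4.** Introduce the moving integral

$$Z(t,y)\doteq\int_y^{y+h}\zeta(t,y')\,dy'=\int_{X(t,y)}^{X(t,y+h)}z(t,x)\,dx.$$

The last interval of integration has length $h(1+\mathcal O(1)M)\le2h$. By (8.2),

$$Z_t=-\big[\mathcal F-zX_t\big]_y^{y+h}+\mathcal O(1)M^3.$$

Moreover, $Z_y=[\zeta]_y^{y+h}$ and $Z_{yy}=[\zeta_y]_y^{y+h}$. Hence (8.3) yields

$$Z_t+\frac{\zeta(t,y)+\zeta(t,y+h)}2\,Z_y-Z_{yy}=\mathcal O(1)(M+\sigma)M^2.$$

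The function $Z$ and the drift are bounded, so the maximum principle applies. Using (8.1) and $M^2T=16Mh$, for $M$ and $\sigma$ small we obtain

$$\|Z(T)\|_{\mathbf L^\infty}\le\frac{Mh}{10}+\mathcal O(1)(M+\sigma)Mh\le\frac{Mh}8.\tag{8.4}$$

**5.** Suppose that $u_i(T,x_0)>M/2$ at some point $x_0=X(T,y_0)$. For $x\in[X(T,y_0-h),x_0]$, the estimate (3.3) gives

$$u_i(T,x)\ge\frac M2-\frac{4h}T-\mathcal O(1)(M+\sigma)M=\frac M4-\mathcal O(1)(M+\sigma)M.$$

Hence $\zeta\ge M/5$ on this interval, and $Z(T,y_0-h)\ge Mh/5$. This contradicts (8.4).

If $u_i(T,x_0)<-M/2$, the same argument on the interval to the right of $x_0$ gives $Z(T,y_0)\le-Mh/5$, again a contradiction. Since $i$ was arbitrary, (3.4) holds. The proof of Proposition 3.1 is complete. ∎

## 9 - Proof of the uniform estimates

Choose $\sigma_0,\eta_0$ so small that Proposition 3.1 applies and the error term in (3.3) is at most $M/2$.

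For $t\le c_0\eta^{-2}$, Lemma 2.1(i) gives

$$\|u(t)\|_{\mathbf L^\infty}\le2\eta\le M/2,\qquad\|u_x(t)\|_{\mathbf L^\infty}\le2\eta/\sqrt t\le1/t.$$

On this initial interval, both (3.2) and (1.6)–(1.8) are therefore satisfied.

Let $T$ be the supremum of the times up to which the solution exists and satisfies (3.2). Assume $T<\infty$. By Lemma 2.1(i), the solution extends beyond $T$. The two norms in (3.2) are continuous for $t>0$, so (3.2) holds at $t=T$ as well.

Proposition 3.1 now gives $\|u(T)\|_{\mathbf L^\infty}\le M/2$. For an interval $J=[a,b]$ of length $MT$, it also gives

$$\int_J|u_{i,x}|\,dx=2\int_J(u_{i,x})_+\,dx-u_i(T,b)+u_i(T,a)\le9M+M.$$

Hence $\|u_x(T)\|_{MT}\le10\,nM$. Both inequalities in (3.2) are thus strict at time $T$, and by continuity they persist for a while. This contradicts the definition of $T$.

Therefore the solution is global and (3.2) holds for all $t>0$. In particular, (1.6) holds. For $t\ge c_0\eta^{-2}$, divide $[a,b]$ into at most $1+(b-a)/(Mt)$ intervals of length at most $Mt$. Summing the second inequality in (3.2) over these intervals gives (1.7), and summing (3.3) gives (1.8).

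If $\bar u$ has period $P$, so does $u(t)$. Apply (1.7) on an interval made of $N$ periods, divide by $N$, and let $N\to\infty$. This gives the bound $CP/t$ and completes the proof of Theorem 1. ∎

## 10 - The vanishing viscosity limit

We return to (1.2) and prove Theorem 2.

**1. (Compactness)** Let $t$ range in a compact subset of $]0,\infty[$. By (1.6)–(1.7), the functions $u^\varepsilon(t)$ remain in a compact subset of $\mathbf L^1_{loc}$. For every test function $\varphi(x)$, the map $t\mapsto\int\varphi u^\varepsilon(t)\,dx$ is Lipschitz continuous, uniformly for $\varepsilon\le1$. On a compact subset of $\mathbf L^1_{loc}$, convergence in distributions is equivalent to strong convergence. Ascoli's theorem thus provides a subsequence converging in $\mathcal C(]0,\infty[\,;\mathbf L^1_{loc})$.

The bounds (1.6)–(1.7) pass to the limit. By dominated convergence, the limit $u$ solves (1.1) in the sense of distributions, including the initial condition. If $\mathcal E$ is a convex entropy with flux $\mathcal Q$, then

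$$\mathcal E(u^\varepsilon)_t+\mathcal Q(u^\varepsilon)_x\le\varepsilon\,\mathcal E(u^\varepsilon)_{xx},$$

and the entropy inequality for $u$ follows in the same way.

**2. (Local identification of the limit)** We use the following part of Theorem 1 in [BiB1]. There exist $\delta,L_0>0$ such that, for data $z,z'\in\mathbf L^1$ with total variation less than $\delta$:

- the solutions $S^\varepsilon_tz$ of (1.2) exist globally and have uniformly small total variation;
- $\|S_t^\varepsilon z-S_t^\varepsilon z'\|_{\mathbf L^1}\le L_0\|z-z'\|_{\mathbf L^1}$;
- as $\varepsilon\to0$, $S^\varepsilon_tz$ converges in $\mathbf L^1_{loc}$ to a limit $S_tz$.

Let $u$ be a limit as in Step 1, with $u(0)\doteq\bar u$. Let $t_0\ge0$ and $J=\,]a,b[$ be such that

$$\operatorname{Tot.Var.}\{\mathbf 1_Ju^\varepsilon(t_0)\}\le\delta/2\qquad\text{for all }\varepsilon>0.\tag{10.1}$$

We claim that, for some constant $\beta$ depending only on $f$,

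$$u(t)=S_{t-t_0}\big(\mathbf 1_Ju(t_0)\big)\qquad\text{on }\ ]a+\beta(t-t_0),\,b-\beta(t-t_0)[.\tag{10.2}$$

Indeed, set $\hat u^\varepsilon(t)\doteq S^\varepsilon_{t-t_0}(\mathbf 1_Ju^\varepsilon(t_0))$. By the result just quoted, along the chosen subsequence $\hat u^\varepsilon(t)$ converges to the right hand side of (10.2). The difference $d\doteq u^\varepsilon-\hat u^\varepsilon$ is bounded, vanishes on $J$ at time $t_0$, and solves

$$d_t+(\bar Ad)_x=\varepsilon d_{xx}$$

with a uniformly bounded averaged matrix $\bar A$.

Rescale to $\varepsilon=1$ and consider the weight $\pi(x)\doteq e^{a-x}+e^{x-b}$. It satisfies $\pi(x-y)\le e^{|y|}\pi(x)$, and $\pi\ge1$ outside $J$. By Duhamel's formula, the function $Y(s)\doteq\|d(t_0+s)/\pi\|_{\mathbf L^\infty}$ satisfies

$$Y(s)\le C'e^{C's}+C'\int_0^s\frac{e^{C'(s-s')}}{\sqrt{s-s'}}\,Y(s')\,ds',$$

with $C'$ depending only on $f$. The singular Gronwall inequality gives $Y(s)\le C''e^{\beta s}$. In the original variables, this means

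$$|d(t,x)|\le C''e^{\beta(t-t_0)/\varepsilon}\big(e^{(a-x)/\varepsilon}+e^{(x-b)/\varepsilon}\big).$$

The right hand side tends to zero on the interval in (10.2), proving the claim.

**3. (Forward uniqueness)** With $C\ge2$ the constant in Theorem 1, choose $\kappa>0$ and decrease $\eta_0$ so that $C\kappa+3C\eta_0\le\delta/2$. By (1.6)–(1.7), the condition (10.1) holds whenever $t_0>0$ and $|J|\le\kappa t_0$.

Suppose that two limits agree at a time $t_0>0$ on an interval $]-r,r[$, where $0<r\le\infty$. By (10.2), they agree for

$$t_0\le t\le\Big(1+\frac\kappa{4\beta}\Big)t_0,\qquad|x|<r-\beta(t-t_0).$$

This argument can be repeated along a geometric sequence of times. The two limits therefore agree on the whole region $\{t\ge t_0,\ |x|<r-\beta(t-t_0)\}$. Taking $r=\infty$ proves forward uniqueness.

**4. (Convergence)** Assume that $\bar u$ has locally bounded variation, and fix $r<\infty$. Each jump of $\bar u$ has size at most $2\eta$. Hence there exists $\ell>0$ such that the variation of $\bar u$ is at most $3\eta$ on every open interval $J\subset[-r,r]$ with $|J|\le\ell$. For these intervals, (10.1) holds with $t_0=0$.

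By (10.2), any two limits agree for $t\le\ell/(4\beta)$ and $|x|<r-\beta t$. By Step 3, they agree on the entire triangle $\{|x|<r-\beta t\}$. Since $r$ is arbitrary, all subsequential limits coincide, and the whole family $u^\varepsilon$ converges. This completes the proof of Theorem 2. ∎
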